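# Extensive Chaos in the Strongly Driven Lorenz-96 Model with Weak Conservative Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the forced and damped Lorenz-96 model is extensively chaotic at large forcing $F$ when its sites are stirred by short-range random rotations. The rotations supply no energy and cannot by themselves separate two trajectories. Their rate $\nu$ must exceed an absolute constant, but it may be held fixed as $F\to\infty$, in which case it becomes negligible compared with the advection rate. First, we show for every system size $N\ge8$ that the sum of the positive Lyapunov exponents is at least $c\nu N$ and that the Kaplan-Yorke dimension is at least $(1-C/\nu)N$, with absolute constants $c$ and $C$. The number of positive exponents and the Hausdorff dimension of the random attractor are also extensive. Second, we consider the strong driving limit. If $\nu$ increases with $F$, however slowly, the dimension density tends to one uniformly in $N$. If $\nu$ is any small multiple of $F^{2/3}$, the energy per site is of order $F^{4/3}$ and the sum of the positive exponents per site is of order $F^{2/3}$. These are the power laws measured in simulations without noise.

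## I. Introduction

Large systems held far from equilibrium are expected to contain a number of chaotic degrees of freedom proportional to their size [1,2]. This property, extensive chaos, is usually tested with the Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_N$. The sum $h$ of the positive exponents measures the rate at which information is produced. The fractal dimension is estimated by the Kaplan-Yorke formula

$$D_\lambda=K+\frac{\lambda_1+\dots+\lambda_K}{|\lambda_{K+1}|},\tag{1}$$

where $K$ is the last index at which the partial sum is non-negative. Chaos is extensive when $h/N$ and the dimension density $\delta_\lambda=D_\lambda/N$ stay away from zero as $N$ grows.

Karimi and Paul [3] computed $D_\lambda$ for the Lorenz-96 model [4] with $N\le50$ and $F\le30$. They found extensive chaos with small oscillatory deviations, and their power-law fit extrapolates to $\delta_\lambda=0.93$ at infinite forcing. Gallavotti and Lucarini [5] continued the simulations to $F=2048$ and reached a different conclusion, $1-\delta_\lambda\sim F^{-2/3}$. They also found $h/N\sim F^{2/3}$ and confirmed Lorenz's observation that the energy per site grows as $F^{4/3}$. These findings are numerical.

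The available proofs of chaos for typical initial conditions require some randomness. Bedrossian, Blumenthal, and Punshon-Smith [6] replaced the constant forcing by white noise and proved $\lambda_1>0$ at each fixed $N\ge7$ for sufficiently weak damping. Their compactness argument does not control the dependence on $N$. Agazzi, Mattingly, and Melikechi [7] proved $\lambda_1>0$ for a random splitting of the model without forcing or damping. Hairer and Stacy [8] obtained asymptotics of exponents under degenerate random forcing. For other systems, Blumenthal, Xue, and Yang [9] bounded half of the spectrum of randomly perturbed coupled standard maps, and Ref. [10] gives quantitative bounds for volume-preserving stochastic flows, including flows with isometric noise. We know of no published lower bound proportional to $N$ for $h$ or $D_\lambda$ along typical trajectories of the forced and damped Lorenz-96 model, with or without noise.

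Here we keep the advection, damping, and constant forcing of Ref. [3] and add a noise that only rotates pairs of sites. Noise of this kind goes back to Kac [11] and is standard in the theory of heat conduction [12]. The contribution of this paper is a set of bounds on the Lyapunov spectrum and on the attractor dimension whose constants do not depend on system size. The main step is the construction of an explicit function of five sites that detects stretching by the advection term. Its translates can be added around the ring, and each gives the same gain. The noise is essential to the proof, and the noise-free problem remains open.

## II. The Lorenz-96 Model

The sites $k$ lie on a ring of size $N\ge8$, with distance $d(j,k)$. The Lorenz-96 vector field is

$$b_k(x)=B_k(x)-x_k+F,\qquad B_k(x)=(x_{k+1}-x_{k-2})x_{k-1}.\tag{2}$$

As in Ref. [7], we write the advection as a sum of triads, $B\cdot\nabla=\sum_kB^{(k)}$, where $B^{(k)}=x_{k-1}(x_{k+1}\partial_k-x_k\partial_{k+1})$.

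For each pair $e=\{j,k\}$, with either orientation, let $\Omega_e$ be the skew matrix of the rotation field $x_j\partial_k-x_k\partial_j$, and let $w_e=2^{-d(j,k)}$. We study the Stratonovich equation

$$dX=b(X)\,dt+\sum_e\sqrt{2\nu w_e}\;\Omega_eX\circ dW_e,\tag{3}$$

where the $W_e$ are independent Brownian motions. Setting $\nu=0$ gives the model of Refs. [3–5]. The noise does not appear in the energy balance,

$$\frac{d}{dt}|X|^2=-2|X|^2+2F\sum_kX_k.\tag{4}$$

The ball $|x|\le F\sqrt N$ is therefore forward invariant and attracts every trajectory. A perturbation $v$ obeys

$$dv=Db(X)v\,dt+\sum_e\sqrt{2\nu w_e}\;\Omega_ev\circ dW_e,\tag{5}$$

and we write $v(t)=M_tv(0)$.

The noise alone generates a rigid rotation of $\mathbb R^N$. In the frame that follows this rotation, Eq. (3) is an ordinary differential equation. It thus defines a flow of diffeomorphisms whose derivatives have deterministic bounds on bounded sets and bounded time intervals. Since $\operatorname{div}b=-N$, we have $\det M_t=e^{-Nt}$.

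**Lemma 1.** *Let $F,\nu>0$. Equation (3) has a unique stationary probability measure $\mu$. Its density $\rho$ is smooth, invariant under translations of the ring, and supported in $|x|\le F\sqrt N$. For every initial condition the Lyapunov exponents exist almost surely and have the same non-random values. The forward equation for two solutions driven by the same noise is hypoelliptic wherever the two points are distinct.*

*Proof.* Let $\mathfrak g$ be the smallest Lie algebra of vector fields that contains the rotations and is closed under brackets with $b$. Rotations act on the finite-dimensional space of polynomial fields of degree at most two. Expanding the exponential shows that $O_*b-b\in\mathfrak g$ for all $O\in SO(N)$.

Take $O=\operatorname{diag}(\sigma_k)$ with $\sigma_k=\pm1$ and $\prod\sigma_k=1$. It multiplies $\partial_k$ by $\sigma_k$, multiplies $B^{(k)}$ by $\sigma_{k-1}\sigma_k\sigma_{k+1}$, and fixes the damping. For $N\ge8$ these characters are distinct and nontrivial. Averaging against them shows that every $\partial_k$ and every $B^{(k)}$ lies in $\mathfrak g$. The brackets $[\partial_{k+1},B^{(k)}]=x_{k-1}\partial_k$ then generate all traceless linear fields.

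Constant and traceless linear fields can assign arbitrary velocities to two distinct points. Hörmander's theorem [13] therefore gives the stated hypoellipticity. For Eq. (3) it also gives smooth stationary densities and the strong Feller property.

Stationary measures exist, and are supported in the ball, by Eq. (4). To prove uniqueness we steer any $x\neq0$ to the line spanned by $\mathbf 1=(1,\dots,1)$. Choose a smooth path of unit vectors $n(t)$ from $x/|x|$ to $\mathbf 1/\sqrt N$, and solve $\dot r=-r+F\,\mathbf 1\cdot n$ with $r(0)=|x|$. If the path is traversed quickly, $r$ stays positive. For $x(t)=rn$ the vector $\dot x-b(x)$ is orthogonal to $x$, so it is produced by a rotational control.

On the line, which includes $x=0$, the uncontrolled motion tends to $F\mathbf 1$. By the support theorem [14], this point belongs to the support of every stationary measure. Distinct ergodic measures of a strong Feller process have disjoint supports, so $\mu$ is unique. It is consequently ergodic and translation invariant.

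Oseledets' theorem gives the exponents for $\mu$-almost every $x$. The probability $\chi(x)$ of obtaining these values from $x$ is invariant under the Markov semigroup, and hence is continuous. The time-averaged transition probabilities converge weakly to $\mu$, so $\chi(x)=\int\chi\,d\mu=1$. ∎

We denote averages over $\mu$ by $\langle\cdot\rangle$ and set $a^2=\langle x_0^2\rangle$. The root-mean-square amplitude $a$ is also the characteristic advection rate, because $B$ is quadratic.

For a fixed history $\omega$ of the noise, the image of $\mu$ under the flow from time $-t$ to time $0$ converges weakly as $t\to\infty$, almost surely, to the sample measure $\mu_\omega$ [15]. This measure is carried by the random attractor $\mathcal A_\omega$, the intersection of the corresponding images of the ball $|x|\le F\sqrt N$.

## III. Results

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line. A constant $C'$ may depend on $N$, $F$, and $\nu$, but not on time.

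**Theorem.** *There is an absolute constant $\nu_0$ such that, for all $N\ge8$ and $\nu_0\le\nu\le F^{2/3}$,*

$$c\,\nu\le\frac hN\le\frac{F}{\sqrt{2\nu}},\tag{6}$$

$$1-\frac C\nu\le\frac{D_\lambda}{N}\le1-\frac{\nu}{3F^2},\tag{7}$$

$$cF\sqrt\nu\le a^2\le\frac{2F^2}{\nu}.\tag{8}$$

*At least $c\nu^3F^{-2}N$ of the Lyapunov exponents exceed $c\nu$. Almost surely, every Borel set $E$ with $\mu_\omega(E)>0$, and in particular $E=\mathcal A_\omega$, has Hausdorff dimension*

$$\dim_HE\ge\Big(1-\frac C\nu-\frac{C\nu}{F}\Big)N.\tag{9}$$

We first derive estimates near one site, then add them around the ring, and finally vary the forcing. We assume $1\le\nu\le F^{2/3}$ from now on. The constant $\nu_0$ is chosen last.

### A. Estimates on a Block of Eight Sites

#### 1. Averaging over rotations

The pair $(X,v)$ has generator $Y+\nu\sum_ew_eR_e^2$, where

$$Y=b(x)\cdot\nabla_x+Db(x)v\cdot\nabla_v,$$

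$$R_{jk}=x_j\partial_{x_k}-x_k\partial_{x_j}+v_j\partial_{v_k}-v_k\partial_{v_j}.$$

We use three nested blocks,

$$I=\{-2,-1,0\},\qquad J=\{-2,\dots,2\},\qquad\Lambda=\{-4,\dots,3\},$$

and write $x_I$ for the restriction of $x$ to $I$. Integrals and the $L^2$ norm $\|\cdot\|$ refer to Lebesgue measure. For a compactly supported $g\in H^1(\mathbb R^{2N})$, define

$$\mathcal E(g)=\sum_ew_e\|R_eg\|^2.$$

Let $\mathcal E_0(g)$ be the part of this sum from pairs that meet $\Lambda$. The $N$ translates of $\mathcal E_0$ add up to at most $16\mathcal E$.

A perturbation can be much larger just outside a block than inside it, and so can the state. We measure this with

$$G_k=\frac{x_k^2}{|x_I|^2}+\frac{v_k^2}{|v_I|^2},\qquad G_\Lambda=\sum_{k\in\Lambda}G_k,\qquad G=\sum_k2^{-d(0,k)}G_k.$$

Note that $G_\Lambda\ge2$. An overbar denotes the Haar average over $O\in SO(8)$, acting by $(x_\Lambda,v_\Lambda)\mapsto(Ox_\Lambda,Ov_\Lambda)$.

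The next lemma combines a Hardy inequality with a one-block estimate of the type used for hydrodynamic limits [16].

**Lemma 2.** *We have*

$$\int Gg^2\le C\big(\|g\|^2+\mathcal E_0(g)\big).\tag{10}$$

*If $H$ depends only on $(x_\Lambda,v_\Lambda)$ and $|H|\le G_\Lambda$, then*

$$\Big|\int(H-\overline H)g^2\Big|\le C\big(\|g\|\,\mathcal E_0(g)^{1/2}+\mathcal E_0(g)\big).\tag{11}$$

*Both statements also hold for functions of $x$ alone, with the $v$ terms omitted.*

*Proof.* Fix $k\notin I$ and $\eta>0$. Put $s=|v_I|^2$ and $\psi_i=v_iv_k/(s+\eta)$ for $i\in I$. Because $I$ has three sites,

$$\sum_{i\in I}R_{ki}\psi_i=\frac{3v_k^2-s}{s+\eta}-\frac{2sv_k^2}{(s+\eta)^2}\ge\frac{v_k^2}{s+\eta}-1.$$

Also $\sum_i\psi_i^2\le v_k^2/(s+\eta)$. Multiply the displayed inequality by $g^2$, integrate by parts, and use $2|g\psi_iR_{ki}g|\le\frac12g^2\psi_i^2+2(R_{ki}g)^2$. Letting $\eta\to0$ yields

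$$\int\frac{v_k^2}{|v_I|^2}\,g^2\le2\|g\|^2+4\sum_{i\in I}\|R_{ki}g\|^2.\tag{12}$$

The same calculation applies to $x$. Since $2^{-d(0,k)}\le4w_{ki}$ for $i\in I$, and $G_k\le2$ for $k\in I$, summation gives Eq. (10).

Now write $g=\bar g+g'$. The Poincaré inequality on $SO(8)$ gives $\|g'\|^2\le C\mathcal E_0(g)$. For $e\subset\Lambda$ we have $R_eg'=R_eg$, so Eq. (12) gives $\int G_\Lambda g'^2\le C\mathcal E_0(g)$.

The average $\overline{G_\Lambda}$ is a finite absolute constant, because $|x_I|^{-2}$ is integrable on the unit sphere of $\mathbb R^8$. Hence $|H-\overline H|\le CG_\Lambda$ and $\int G_\Lambda\bar g^2\le C\|g\|^2$. Finally, $\int(H-\overline H)\bar g^2=0$ by rotation invariance. Applying the Cauchy-Schwarz inequality to the remaining terms $2\bar gg'+g'^2$ proves Eq. (11). ∎

#### 2. A local measure of stretching

Let $A\ge\sqrt F$ be an amplitude scale, and set

$$m=x_2v_1-x_1v_2,\qquad q=\frac{v_0\,m}{|v_I|\,|v_J|},\qquad\Delta=A^2+|x_J|^2.$$

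Our test function is

$$f=\frac{q+x_0}{\Delta}.\tag{13}$$

The term $q$ responds to the shear generated by one triad. The term $x_0$ responds to the forcing, which keeps the amplitude from being small.

**Lemma 3.** *The function $f$ satisfies $|f|\le1/A$, $|\nabla_xf|\le C/A^2$, and*

$$|Yf|\le CG_\Lambda,\qquad\sum_ew_e(R_ef)^2\le\frac{CG}{A^2}.\tag{14}$$

*The function $Yf$ depends only on the sites of $\Lambda$, and there is an absolute $c_1>0$ such that*

$$\overline{Yf}\ge c_1U,\qquad U=\frac{F+|x_\Lambda|^2}{A^2+|x_\Lambda|^2}.\tag{15}$$

*The part $f^\flat=x_0/\Delta$ satisfies Eq. (14) with the $v$ terms omitted, and $\overline{b\cdot\nabla f^\flat}\ge\frac35F/(A^2+|x_\Lambda|^2)$.*

*Proof.* We have $|q|\le|x_J|$ and $\Delta\ge2A|x_J|$. Differentiation gives

$$|\nabla_xf|\le\frac C\Delta,\qquad|\nabla_vf|\le\frac{C|x_J|}{\Delta\,|v_I|},\qquad v\cdot\nabla_vf=0.$$

The components of $b$ and of $DB\,v$ in $J$ involve only the sites of $\Lambda$. They are bounded by $C(|x_\Lambda|^2+F)$ and $C|x_\Lambda||v_\Lambda|$, respectively. Therefore

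$$|Yf|\le C\Big(1+\frac{|x_\Lambda|^2}{|x_I|^2}+\frac{|x_\Lambda||v_\Lambda|}{|x_I||v_I|}\Big)\le CG_\Lambda.$$

The derivative $R_ef$ vanishes unless $e=\{i,k\}$ with $i\in J$, and then $(R_ef)^2\le C(G_i+G_k)/A^2$. Summing with the weights $w_e$ completes Eq. (14).

To compute the average, write

$$Y=\sum_kZ_k+F\sum_k\partial_{x_k}-x\cdot\nabla_x-v\cdot\nabla_v,$$

where the triad $B^{(k)}$ contributes

$$Z_k=x_{k-1}R_{k+1,k}+v_{k-1}\big(x_{k+1}\partial_{v_k}-x_k\partial_{v_{k+1}}\big).$$

Some reflection of $\mathbb R^8$ fixes both $x_\Lambda$ and $v_\Lambda$, so the averages over $SO(8)$ and $O(8)$ agree. A function that is odd under $(x_k,v_k)\mapsto(-x_k,-v_k)$ for some $k\in\Lambda$ therefore has zero average.

The function $q/\Delta$ is odd at the sites $0,1,2$ and even elsewhere, while $f^\flat$ is odd only at $0$. The operator $Z_k$ reverses the parity at $k-1,k,k+1$, the operator $\partial_{x_k}$ reverses it at $k$, and the damping preserves it. Each resulting term is bounded by $CG_\Lambda$, and only two can have a nonzero average:

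$$\overline{Yf}=\overline{Z_1(q/\Delta)}+F\,\overline{\partial_{x_0}f^\flat}.$$

Consider the first term. Both $q$ and $\Delta$ are invariant under $R_{21}$. The rest of $Z_1$ is the shear $T=v_0(x_2\partial_{v_1}-x_1\partial_{v_2})$. It leaves $x$ and $v_I$ unchanged, and it satisfies $Tm=v_0(x_1^2+x_2^2)$ and $T|v_J|=v_0m/|v_J|$. Using $m^2\le(x_1^2+x_2^2)(v_1^2+v_2^2)$, we find

$$Tq=\frac{v_0^2\big[(x_1^2+x_2^2)|v_J|^2-m^2\big]}{|v_I|\,|v_J|^3}\ge\frac{v_0^2\,|v_I|\,(x_1^2+x_2^2)}{|v_J|^3}\ge\frac{|v_0|^3(x_1^2+x_2^2)}{|v_\Lambda|^3}.$$

For unit vectors $x_\Lambda$ and $v_\Lambda$, the average of $|v_0|^3(x_1^2+x_2^2)$ is a continuous function of the two vectors. It is strictly positive, since each factor is nonzero for almost every rotation. By compactness it has a positive minimum, and so

$$\overline{Z_1(q/\Delta)}\ge\frac{c\,|x_\Lambda|^2}{A^2+|x_\Lambda|^2}.$$

For the second term, $\partial_{x_0}f^\flat=(\Delta-2x_0^2)/\Delta^2$. Averaging first over permutations of the five sites of $J$ gives $(A^2+\frac35|x_J|^2)/\Delta^2$, which is at least $\frac35(A^2+|x_\Lambda|^2)^{-1}$. This proves Eq. (15) and the assertion about $f^\flat$. ∎

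#### 3. The stationary amplitude

We now prove Eq. (8). We start from the standard entropy balance, a version of which appears in Ref. [6]. Multiply the stationary equation $\nu\sum_ew_eR_e^2\rho=\operatorname{div}(b\rho)$ by $\ln(1+\rho/\eta)$ and integrate. The result is

$$\nu\sum_ew_e\int\frac{(R_e\rho)^2}{\rho+\eta}=N\int\big[\rho-\eta\ln(1+\rho/\eta)\big]\le N.$$

The function $\sqrt\rho$ is Lipschitz, because $\rho$ is non-negative, smooth, and compactly supported. Letting $\eta\to0$ gives $4\nu\mathcal E(\sqrt\rho)\le N$. By translation invariance, $\sum_{k\neq0}w_{0k}\|R_{0k}\sqrt\rho\|^2\le1/(2\nu)$, and hence

$$\|R_{01}\sqrt\rho\|^2\le\frac1{2\nu},\qquad\mathcal E_0(\sqrt\rho)\le\frac4\nu.\tag{16}$$

Equation (4) gives $a^2=F\langle x_0\rangle$. Since $x_0=R_{01}x_1$,

$$\langle x_0\rangle=-2\int x_1\sqrt\rho\,R_{01}\sqrt\rho\le a\sqrt{2/\nu}.$$

This is the upper bound in Eq. (8).

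For the lower bound, stationarity and Eqs. (10), (14), and (16) give

$$\langle b\cdot\nabla f^\flat\rangle=2\nu\sum_ew_e\int\sqrt\rho\,(R_e\sqrt\rho)(R_ef^\flat)\le\frac{C\sqrt\nu}{A}.$$

By Eq. (11), replacing $b\cdot\nabla f^\flat$ with its rotational average changes the left side by at most $C/\sqrt\nu$. Lemma 3 then yields

$$\Big\langle\frac{A^2}{A^2+|x_\Lambda|^2}\Big\rangle\le C\Big(\frac{A^2}{F\sqrt\nu}+\frac{A\sqrt\nu}{F}\Big).$$

Take $A=A_*$, where $A_*^2=\epsilon F\sqrt\nu$. Because $\nu\le F^{2/3}$, the right side is at most $C(\epsilon+\sqrt\epsilon)$. Fix an absolute $\epsilon\le1$ that makes this at most $1/2$, and require $\nu_0\ge\epsilon^{-2}$ so that $A_*^2\ge F$. Then

$$\Big\langle\frac{|x_\Lambda|^2}{A_*^2+|x_\Lambda|^2}\Big\rangle\ge\frac12.\tag{17}$$

In particular $8a^2\ge A_*^2/2$, which completes Eq. (8).

### B. The Fractal Dimension as a Function of System Size

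#### 1. Adding the local estimates

Let $f_j$ and $U_j$ be the translates of $f$ and $U$ around the ring. For a small absolute constant $\theta$, define

$$\beta=\theta\min(\nu,A^2/\nu),\qquad\Phi=-\beta\sum_jf_j,\qquad V(x)=c_1\beta\sum_j\big(U_j-\tfrac14\big).$$

**Lemma 4.** *The constant $\theta$ can be chosen so that, for every $A\ge\sqrt F$ and every compactly supported $g\in H^1(\mathbb R^{2N})$,*

$$\int g^2\Big[Y\Phi+\frac\nu2\sum_ew_e(R_e\Phi)^2\Big]-2\nu\mathcal E(g)\le-\int Vg^2.\tag{18}$$

*Proof.* Equations (11), (14), and (15), with Young's inequality, give

$$\int g^2\,Yf\ge c_1\int g^2\big(U-\tfrac18\big)-C\mathcal E_0(g).$$

Adding the translates yields

$$\int g^2\,Y\Phi\le-c_1\beta\int g^2\sum_j\big(U_j-\tfrac18\big)+C\beta\mathcal E(g).$$

Each $R_e$ acts on at most ten of the $f_j$. Equations (10) and (14) therefore give

$$\frac\nu2\int g^2\sum_ew_e(R_e\Phi)^2\le\frac{C\nu\beta^2}{A^2}\big(N\|g\|^2+\mathcal E(g)\big).$$

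We have $\nu\beta^2/A^2\le\theta\beta$ and $\beta\le\theta\nu$. For small $\theta$, the term containing $N\|g\|^2$ is at most $c_1\beta N\|g\|^2/8$, and the two terms containing $\mathcal E(g)$ total at most $2\nu\mathcal E(g)$. ∎

We use $e^\Phi$ as a weight, in the manner of Davies' method for heat kernels [17]. Let $\tilde Y$ be a smooth vector field of divergence $-2N$, and let $P(x)$ be a smooth bounded potential. Suppose that $u\ge0$ is a smooth, compactly supported solution of

$$\partial_tu=-\operatorname{div}(\tilde Yu)+\nu\sum_ew_eR_e^2u+Pu.\tag{19}$$

In both applications below, smoothness and compact support are inherited from the initial data through the flow of Sec. II.

For $p\ge2$, set $y=u^{p/2}$ and $g=ye^{\Phi/2}$. The function $\Phi$ is bounded, and it is smooth away from finitely many subspaces of codimension three. Its gradient is locally square integrable by the bounds in Lemma 3. Thus $g\in H^1$, and integration by parts gives

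$$\frac{d}{dt}\|g\|^2=\int g^2\big[\tilde Y\Phi+2(p-1)N+pP\big]-\nu\sum_ew_e\int\Big[4\big(1-\tfrac1p\big)(R_ey)^2+2y\,R_ey\,R_e\Phi\Big]e^\Phi.$$

Since $p\ge2$, the last integrand is at least $2(R_eg)^2-\frac12g^2(R_e\Phi)^2$. Lemma 4 now gives

$$\frac{d}{dt}\int u^pe^\Phi\le\int u^pe^\Phi\big[-V+(\tilde Y-Y)\Phi+2(p-1)N+pP\big].\tag{20}$$

#### 2. The Lyapunov spectrum

The use of decay in $L^2(dv)$ to force growth of a random matrix product goes back to Furstenberg [18] and Virtser [19]. The additional information in Eq. (20) is that the decay rate is proportional to $N$.

Take $A=A_*$, $\tilde Y=Y$, $p=2$, and $P=V/2$. Since $\Phi$ is bounded, Eq. (20) implies $\|u(t)\|\le C'e^{Nt}\|u(0)\|$. By the Feynman-Kac formula, for any non-negative $\psi\in L^2$,

$$\int u(t)\,\psi=\int u(0,x,v)\;\mathbb E_x\Big[e^{\frac12\int_0^tV(X_s)ds}\,\psi(X_t,M_tv)\Big]dx\,dv.$$

Choose $\psi=e^{-|v|^2/2}$ for $|x|\le F\sqrt N$, and $\psi=0$ otherwise. Let $u(0)$ increase to $\rho(x)e^{-|v|^2/2}$ through smooth functions of compact support. The integral over $v$ is then Gaussian, and we obtain

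$$\mathbb E_\mu\Big[e^{\frac12\int_0^tV(X_s)ds}\,\det(1+M_t^{\mathsf T}M_t)^{-1/2}\Big]\le C'e^{Nt}.$$

Jensen's inequality and stationarity give

$$\frac1{2t}\,\mathbb E_\mu\ln\det(1+M_t^{\mathsf T}M_t)\ge\frac{\langle V\rangle}2-N-\frac{\ln C'}t.$$

The singular values of $M_t$ grow at the rates $\lambda_i$ and are bounded by $e^{C't}$. By dominated convergence, the left side tends to $h$.

Equation (17) gives $\langle U_j\rangle\ge1/2$, so $\langle V\rangle\ge c_1\beta N/4$. Also $\beta\ge\theta\epsilon\nu$, because $F/\sqrt\nu\ge\nu$. Hence

$$h\ge\Big(\frac{c_1\theta\epsilon}{8}\,\nu-1\Big)N.$$

For large $\nu_0$ this is the lower bound in Eq. (6).

Let $S(k)=\lambda_1+\dots+\lambda_k$, interpolated linearly between integers. This concave function has its maximum $h$ at some $k_+>0$. It vanishes at $D_\lambda$ and ends at $S(N)=-N$. Concavity on $[k_+,N]$ gives $h(N-D_\lambda)\le N(D_\lambda-k_+)$. Therefore $D_\lambda\ge Nh/(h+N)$, which proves the lower bound in Eq. (7).

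The upper bounds follow from the usual trace estimate for volumes [20]. Let $Q$ be the symmetric part of $DB(x)$. Up to transposition, its only nonzero entries are $Q_{k,k+1}=x_{k+2}/2$ and $Q_{k,k+2}=-x_{k+1}/2$. Thus $\operatorname{tr}Q=0$ and $\operatorname{tr}Q^2=|x|^2$.

Rotations do not change volumes. A $k$-dimensional volume element with orthogonal projection $\Pi$ therefore grows at the logarithmic rate

$$\operatorname{tr}(\Pi Q)-k=\operatorname{tr}\big[(\Pi-k/N)Q\big]-k\le|x|\sqrt{k(N-k)/N}-k.$$

Averaging in time gives

$$S(k)\le a\sqrt{k(N-k)}-k.\tag{21}$$

The right side is concave, so Eq. (21) also holds between integers. It implies $h\le aN/2$ and $D_\lambda\le Na^2/(1+a^2)$. Together with Eq. (8), these are the upper bounds in Eqs. (6) and (7).

Finally, let $n$ be the number of exponents larger than $h/(2N)$. Then

$$h\le S(n)+h/2\le a\sqrt{nN}+h/2.$$

It follows that $n\ge h^2/(4a^2N)\ge c\nu^3F^{-2}N$, as the theorem states.

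#### 3. The Hausdorff dimension

Equation (1) is only an estimate of the geometric dimension of an attractor. We bound the latter directly from the statistics of pairs of trajectories, whose relation to the tangent dynamics was developed by Baxendale and Stroock [21].

Let $X$ and $X'$ solve Eq. (3) with the same noise and with independent initial values of law $\mu$. Use the coordinates $x=(X+X')/2$ and $v=X'-X$. Because $b$ is quadratic, the joint density $u$ satisfies Eq. (19) exactly, with

$$\tilde Y=Y+\tfrac14B(v)\cdot\nabla_x,\qquad P=0.$$

Its support stays in a fixed compact set.

This time we take $A^2=F$, so that $U_j\equiv1$ and $\beta=\theta\min(\nu,F/\nu)$. Put $p=c_1\beta/8$, which makes $V=6pN$. Since $F/\nu\ge\sqrt\nu$, we have $p\ge2$ when $\nu_0$ is large.

By Lemma 3, $|(\tilde Y-Y)\Phi|\le C'|v|^2$. Choose $r>0$ so that this is at most $3pN$ for $|v|\le r$. Equation (20) becomes

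$$\frac{d}{dt}\int u^pe^\Phi\le-pN\int u^pe^\Phi+C'\int_{|v|\ge r}u^p.\tag{22}$$

The last integral is bounded for $t\ge1$. Indeed, by Lemma 1 every integrable solution of Eq. (19) on $(0,2)\times\{v\ne0\}$ is smooth. The closed graph theorem then bounds its supremum on a given compact subset by a constant times its $L^1$ norm. We apply this to the time translates of the probability density $u$.

It follows from Eq. (22) that $u(t)$ is bounded in $L^p$ uniformly in time. By Hölder's inequality,

$$\sup_t\int|v|^{-s}u(t)<\infty\qquad\text{for }0<s<N(1-1/p).$$

The law of $(X,X')$ converges weakly to $\mathbb E[\mu_\omega\otimes\mu_\omega]$. Lower semicontinuity therefore gives

$$\mathbb E\iint|z-z'|^{-s}\,d\mu_\omega(z)\,d\mu_\omega(z')<\infty.$$

A set that carries a nonzero measure of finite $s$-energy has Hausdorff dimension at least $s$ [22]. Let $s$ increase to $N(1-1/p)$ along a sequence. Since $1/p\le C/\nu+C\nu/F$, this proves Eq. (9) and completes the proof of the theorem. ∎

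### C. The Fractal Dimension as a Function of Forcing

Equation (8) bounds the ratio of the noise rate to the advection rate,

$$\frac\nu a\le C\Big(\frac{\nu}{F^{2/3}}\Big)^{3/4}.\tag{23}$$

We consider three ways of approaching the strong driving limit.

First, hold $\nu$ at a sufficiently large constant value. The noise rate is then a fixed multiple of the damping rate, and $\nu/a\to0$ as $F\to\infty$. The quantities $h/N$, $\delta_\lambda$, and $\dim_H\mathcal A_\omega/N$ are bounded away from zero for all $N\ge8$ and all $F\ge\nu^{3/2}$. By Eq. (7), the dimension densities at any two system sizes differ by at most $C/\nu$. In particular, no system size is non-chaotic, in contrast with the periodic windows found at $F=5$ in Ref. [3].

Second, let $\nu\to\infty$ with $\nu=o(F^{2/3})$. The ratio in Eq. (23) still vanishes, and Eqs. (7) and (9) give

$$\frac{D_\lambda}{N}\to1,\qquad\frac{\dim_H\mathcal A_\omega}{N}\to1,$$

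uniformly in $N$. The chaotic length scale $\xi_\delta=1/\delta_\lambda$ of Ref. [2] shrinks to one lattice spacing. A limiting density of $0.93$ therefore cannot persist under perturbations of vanishing relative strength. The limit we obtain is the one proposed in Ref. [5].

Third, take $\nu=\kappa F^{2/3}$ for any fixed $\kappa\in(0,1]$, with $F$ large enough that $\nu\ge\nu_0$. The relative strength of the noise is at most $C\kappa^{3/4}$. A fraction $c\kappa^3$ of the exponents, independent of both $N$ and $F$, exceed $c\kappa F^{2/3}$. The other bounds are listed in Table I. For the energy and for $h$, the upper and lower bounds have the same power of $F$, and it is the measured power. For $1-\delta_\lambda$, only the upper bound has the measured power.

| Quantity | Simulations, $\nu=0$ [5] | Lower bound | Upper bound |
|---|---|---|---|
| $a^2$ | $F^{4/3}$ | $c\kappa^{1/2}F^{4/3}$ | $2\kappa^{-1}F^{4/3}$ |
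| $h/N$ | $F^{2/3}$ | $c\kappa F^{2/3}$ | $(2\kappa)^{-1/2}F^{2/3}$ |
| $1-\delta_\lambda$ | $F^{-2/3}$ | $\kappa F^{-4/3}/3$ | $C\kappa^{-1}F^{-2/3}$ |

*Table I. Measured power laws for the noise-free model, and the bounds proved for Eq. (3) with $\nu=\kappa F^{2/3}$. The bounds hold for every $N\ge8$.*

## IV. Conclusions

We have shown that the constantly forced Lorenz-96 model, perturbed by random rotations, is extensively chaotic at large forcing. The result covers the sum and the number of positive Lyapunov exponents, the Kaplan-Yorke dimension, and the Hausdorff dimension of the attractor. All of the energy comes from the constant forcing, and all of the stretching comes from the advection. The noise makes the local orientation of the state and its perturbation nearly isotropic, so that every triad contributes to the growth of volumes.

Several questions remain. The argument needs $\nu\ge\nu_0$, because the gain from each site must exceed the contraction caused by the damping. It gives no lower bound for $\nu=0$. We have not evaluated $\nu_0$, and we make no claim at moderate values such as $F=5$ or $F=10$. Our bounds confine $D_\lambda/N$ to a narrow interval, but they do not show that it converges as $N\to\infty$ at fixed parameters. They also do not resolve the small oscillations with system size reported in Ref. [3].
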